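\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\title{Locally moving groups acting properly on CAT(0) cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this article, we characterise Thompson's groups by means of cubical geometry. Let $G$ be a finitely generated locally moving group of homeomorphisms of the interval or the circle, in which finitely many elements with non-dense supports generate a subgroup acting minimally. We prove that $G$ acts metrically properly on a CAT(0) cube complex, possibly of infinite dimension, if and only if it is topologically conjugate into Thompson's group $F$ or $T$. The theorem covers all finitely generated simple locally moving groups and all finitely generated groups of circle homeomorphisms containing $F$. It also decides which finitely generated Bieri--Strebel groups of the unit interval admit such an action. In particular, Cleary's golden ratio group does not.
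\end{abstract}

\tableofcontents

\section{Introduction}

Farley proved that Thompson's groups $F$, $T$ and $V$ act properly on CAT(0) cube complexes \cite{Far03,Far05}. Here and below, cube complexes may be infinite-dimensional and locally infinite, and \emph{proper} means metrically proper. The existence of such an action is also known as Property PW \cite{Cor}.

The groups $F$ and $T$ belong to a very large family. Let $N$ be either the interval $(0,1)$ or the circle $S^1$. A group of orientation-preserving homeomorphisms of $N$ is \emph{locally moving} if, for every open arc $I \subset N$, the subgroup of the elements supported in $I$ has no global fixed point in $I$. Examples include the groups of Bieri and Strebel \cite{BS}, among which Stein's groups \cite{Ste} and Cleary's golden ratio group $F_\tau$ \cite{Cle}, as well as many groups of piecewise projective homeomorphisms; see \cite{BMRT}. Since these groups share much of their algebraic structure with Thompson's groups, it is natural to ask how far Farley's theorem extends.

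\begin{question}\label{question}
Which finitely generated locally moving groups act properly on CAT(0) cube complexes?
\end{question}

Let us look at $T$ first. Each of its elements sends all but finitely many standard dyadic intervals to standard dyadic intervals. The number of exceptions is a proper function on $T$, and this is what produces a proper action on a cube complex. Conversely, the family of standard dyadic intervals determines the piecewise linear structure. Our main result shows that such a family can be extracted from an arbitrary proper action, even though the cube complex is not assumed to be related to the circle in any way.

\begin{definition}
A group of homeomorphisms of $N$ is \emph{fragmented} if it is generated by finitely many elements, each of which is the identity on some open arc.
\end{definition}

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated locally moving group of homeomorphisms of $N$. Assume that some fragmented subgroup of $G$ acts minimally on $N$. The following statements are equivalent:
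\begin{itemize}
\item $G$ acts properly on a CAT(0) cube complex;
\item a homeomorphism of $N$ conjugates $G$ into $F$ (if $N=(0,1)$) or into $T$ (if $N=S^1$).
\end{itemize}
\end{thm}

No regularity is required of the elements of $G$. We do not know whether the assumption on fragmented subgroups can be removed, but it is automatic in the following cases.

\paragraph{Applications.} First, Question \ref{question} has a complete answer for simple groups and for overgroups of $F$.

\begin{cor}\label{cor:simple}
Let $G \leq \mathrm{Homeo}_+(S^1)$ be a finitely generated group. Assume that $G$ is simple and locally moving, or that $G$ contains the standard copy of $F$. Then $G$ acts properly on a CAT(0) cube complex if and only if it is conjugate into $T$.
\end{cor}

Next, let $\Lambda \leq \mathbb{R}_{>0}$ be a non-trivial subgroup and $A \subset \mathbb{R}$ a $\mathbb{Z}[\Lambda]$-submodule containing $1$. The \emph{Bieri--Strebel group} $G(A,\Lambda)$ consists of the piecewise linear homeomorphisms of $[0,1]$ with slopes in $\Lambda$ and with finitely many breakpoints, all in $A$.

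\begin{cor}\label{cor:BS}
A finitely generated Bieri--Strebel group $G(A,\Lambda)$ acts properly on a CAT(0) cube complex if and only if $\Lambda$ is generated by an integer and $A \subset \mathbb{Q}$.
\end{cor}

Thus Cleary's group $F_\tau=G(\mathbb{Z}[\tau],\langle \tau \rangle)$, where $\tau$ is the golden ratio, and Stein's group $F_{2,3}=G(\mathbb{Z}[1/6],\langle 2,3 \rangle)$ do not act properly on CAT(0) cube complexes. Neither do their versions acting on the circle or on the Cantor set, since these contain them.

\paragraph{Comparison to earlier work.} Previous results on these groups rule out embeddings into specific cubulated groups. Lodha proved that $F_{2,3}$ does not embed into $F$ \cite{Lod}, Hyde and Moore proved the same for $F_\tau$ \cite{HM}, and Hyde, Skipper and Zaremsky recently showed that $F_{2,3}$ does not embed into $V$ \cite{HSZ}. Corollary \ref{cor:BS} implies these three statements.

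The classical obstructions to acting properly on a cube complex of arbitrary dimension come from small subgroups: distorted cyclic subgroups \cite{Hag}, and polycyclic subgroups which are not virtually abelian \cite{Cor}. They also obstruct free actions, so they cannot apply to $F_\tau$, which does act freely (Remark \ref{remark:free}). The work closest to ours is due to Matte Bon, Nekrashevych and Zheng \cite{MNZ}, who use commuting subgroups to describe the commensurating actions of many branch groups, and deduce that the Grigorchuk group does not have Property PW. We also start from commuting subgroups. In \cite{MNZ}, the faithful actions which matter come from orbits of boundary points. For locally moving groups, there are in addition halfspaces associated to arcs. They are what makes a proper action possible, and most of our work consists in analysing them.

\paragraph{Organisation of the article.} Section \ref{section:pre} collects preliminary lemmas. In Section \ref{section:traces}, we associate to each halfspace a subset of $N$, and obtain an almost invariant family of arcs. The \emph{depth} of a point is the number of these arcs around it. In Section \ref{section:depth}, we deduce from properness that only finitely many points have a given finite depth. For this we expand short arcs to a definite size, as in the expansion procedures of smooth one-dimensional dynamics (see for instance \cite{DKN}), with the depth in place of the derivative. In Section \ref{section:conjugacy}, we improve the family of arcs and prove Theorem \ref{thm:main}. The corollaries are proved in Section \ref{section:applications}.

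\section{Preliminaries}\label{section:pre}

\subsection{Conventions}

All homeomorphisms preserve the orientation. We write $S^1=\mathbb{R}/\mathbb{Z}$ and identify $(0,1)$ with $S^1 \setminus \{0\}$. So all our groups act on the circle, and $F$ is the stabiliser of $0$ in $T$.

An \emph{arc} is a closed connected subset $U \subsetneq S^1$ with more than one point. Its length is $|U|$ and its interior is $U^\circ$. An \emph{open arc} is a non-empty connected open proper subset. A family of arcs, possibly with repetitions, is \emph{null} if for every $\varepsilon>0$ only finitely many of its members have length at least $\varepsilon$.

A point $x$ has two \emph{sides}, $x^+$ and $x^-$. An arc \emph{covers} $x^+$ if it contains $[x,x+\varepsilon]$ for some $\varepsilon>0$, and similarly for $x^-$. If a homeomorphism $g$ has a fixed point, its \emph{bumps} are the components of $\{x \mid gx \neq x\}$; otherwise, it has no bump. The forward orbits in a bump converge to one of its endpoints $p$ along one side $p^\pm$. This side is the \emph{sink} of the bump.

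\subsection{Locally moving groups}

We use the following facts from \cite{BMRT}. The second one goes back to \cite{Bri,KKL}.

\begin{prop}\label{prop:BMRT}
Let $L$ be a locally moving group of homeomorphisms of an open interval $I$, and let $L_c$ be its subgroup of compactly supported elements. Then $[L_c,L_c]$ is simple; $L$ contains a subgroup isomorphic to $F$; and every compact subset of $I$ can be sent into every non-empty open subinterval by an element of $L$.
\end{prop}

Let $G$ be a locally moving group of homeomorphisms of $N$. For an open arc $I \subset N$, let $D_I$ be the commutator subgroup of the group of the elements of $G$ compactly supported in $I$. Let $D$ be the subgroup generated by all the $D_I$.

\begin{lemma}\label{lem:DI}
Let $I \subset N$ be an open arc.
\begin{itemize}
\item[(i)] The group $D_I$ is infinite, simple, and locally moving on $I$.
\item[(ii)] If $I$ is covered by open arcs $I_\alpha \subset N$, then $D_I$ lies in the subgroup generated by the $D_{I_\alpha}$.
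\item[(iii)] For every $a \in D_I$, there is a finitely generated subgroup $B \leq D_I$ all of whose finite-index subgroups contain $a$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J \subset I$ be an open arc and $x \in J$. Choose $g \in G$ compactly supported in $J$ with $gx \neq x$, and then $h \in G$ with $hx \neq x$, supported in a small neighbourhood of $x$ which is disjoint from its image under $g$. The commutator of $g$ and $h$ belongs to $D_J$ and moves $x$. Together with Proposition \ref{prop:BMRT}, this proves (i).

Let $L$ be generated by the $D_J$, where $J$ ranges over the open arcs contained in some $I \cap I_\alpha$. It is locally moving on $I$. Every $a \in D_I$ is a product of commutators of elements supported in a common compact subset of $I$. An element of $L$ sends this subset into one of the arcs $J$, and so conjugates $a$ into $L$. This proves (ii).

Fix a copy $F_0 \leq D_I$ of $F$. As $F$ is not residually finite, some $r \neq 1$ lies in all the finite-index subgroups of $F_0$. By simplicity, $a$ is a product of $D_I$-conjugates of $r^{\pm 1}$. The corresponding conjugates of $F_0$ generate a subgroup $B$ as in (iii).
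\end{proof}

In particular, every arc contained in $N$ can be sent into every open arc by an element of $D$.

\subsection{Commensurated subsets}

A subset $M$ of a $G$-set $S$ is \emph{commensurated} if $\ell(g):=|gM \triangle M|$ is finite for every $g \in G$. If $G$ acts on a CAT(0) cube complex with base vertex $o$, we can take for $S$ the set of halfspaces and for $M$ the set of those containing $o$. Then $\ell(g)$ is twice the combinatorial distance from $o$ to $go$. So the action is proper exactly when $\ell$ has finite sublevel sets. This is all we need to know about cube complexes.

If $A \leq G$ is finitely generated, only finitely many $A$-orbits meet both $M$ and $S \setminus M$, because each of them meets $aM \triangle M$ for some generator $a$. An orbit is \emph{essential} if both intersections are infinite.

The next lemma restricts how a centraliser can act on essential orbits. For cyclic $A$, it reflects the product decomposition of the median set of an isometry \cite{Gen}; for two finitely generated groups, compare with \cite[Theorem 3.1]{MNZ}. We give a direct proof, based on the transfer morphism of \cite{Cor}.

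\begin{lemma}\label{lem:centraliser}
Let $A,B \leq G$ be two commuting subgroups, with $A$ finitely generated and $B$ infinite simple. Then $B$ fixes pointwise every essential $A$-orbit.
\end{lemma}

\begin{proof}
The group $B$ permutes the finitely many essential orbits, so it preserves each of them. Let $O$ be one, viewed as a Schreier graph of $A$. An element of $B$ fixing a vertex of $O$ fixes all of them, so $B$ acts on $O$ trivially or freely. Assume that it acts freely.

Set $Y=M \cap O$, and let $K$ be a finite connected subgraph containing all the edges between $Y$ and $O \setminus Y$. Choose $b \in B$ with $bK \cap K=\emptyset$. By connectedness, $bK$ misses some $Y_1 \in \{Y,O \setminus Y\}$ and $K$ misses some $Y_2 \in \{bY,O \setminus bY\}$. No edge leaves $Y_1 \cap Y_2$, so this set is empty. As $Y \cap bY$ and $O \setminus (Y \cup bY)$ are infinite, it follows that $Y$ and $bY$ are nested. But $b \mapsto |bY \setminus Y|-|Y \setminus bY|$ is a morphism $B \to \mathbb{Z}$, which must vanish. Hence $bY=Y$. So $b$ preserves the non-empty set of edges leaving $Y$, contradicting $bK \cap K=\emptyset$.
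\end{proof}

\subsection{A criterion for conjugacy into $T$}

\begin{lemma}\label{lem:criterion}
Let $G \leq \mathrm{Homeo}_+(S^1)$ preserve a dense subset $Y$, and let $h : Y \to \mathbb{N}$ be a function such that:
\begin{itemize}
\item $Y_n:=\{y \in Y \mid h(y) \leq n\}$ is finite for every $n$;
\item for every $g \in G$, there is a finite subset $P_g \subset Y$ such that $h \circ g-h$ is constant on the intersection of $Y$ with each component of $S^1 \setminus P_g$.
\end{itemize}
Then, for every $o \in Y$, there is a homeomorphism $\varphi$ such that $\varphi(o)=0$ and $\varphi G \varphi^{-1} \leq T$.
\end{lemma}

\begin{proof}
Cut the circle at $o$ to get an interval. Subdivide it repeatedly according to the following rule: an interval is split at the leftmost of the points of $Y$ in its interior where $h$ is minimal. We get a binary tree $\mathcal{T}$ of intervals. For $n \geq h(o)$, call \emph{$n$-gaps} the intervals into which $Y_n$ cuts the circle. If the interior of an interval meets $Y_n$, its splitting point lies in $Y_n$. So the $n$-gaps belong to $\mathcal{T}$, and every point of $Y \setminus \{o\}$ is a splitting point. Matching $\mathcal{T}$ with the tree of standard dyadic intervals therefore gives an order-preserving bijection from $Y$ to the dyadic points. It extends to a homeomorphism $\varphi$ with $\varphi(o)=0$.

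Fix $g \in G$. Choose $n \geq h(o)$ so large that $P_g \subset Y_n$, and that $gP_g \cup \{o\} \subset Y_{n+\kappa}$ for each of the finitely many values $\kappa$ of $h \circ g-h$. Let $K$ be an $n$-gap. The function $h \circ g-h$ takes a constant value $\kappa$ on $Y \cap K$, except possibly at endpoints lying in $P_g$. Thus $gK$ is an $(n+\kappa)$-gap, and $g : K \to gK$ commutes with the splitting rule. Consequently, $\varphi g \varphi^{-1}$ maps the standard dyadic interval $\varphi(K)$ affinely onto the standard dyadic interval $\varphi(gK)$. Hence $\varphi g \varphi^{-1} \in T$.
\end{proof}

\section{Traces of halfspaces}\label{section:traces}

In this section, $G$ is a locally moving group acting on a set $S$ and commensurating a subset $M$.

\begin{definition}
The \emph{trace} $C(s)$ of $s \in S$ is the complement in $N$ of the union of the open arcs $I$ such that $D_I$ fixes $s$. We denote by $S_1$ the set of the elements whose trace is a single point, and by $S_2$ the set of those whose trace has at least two points.
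\end{definition}

We have $C(gs)=gC(s)$. By Lemma \ref{lem:DI}(ii), $D_I$ fixes $s$ if and only if $I \cap C(s)=\emptyset$.

Let $W$ be the set of the $s \in M \cap S_2$ whose trace lies in an arc of length less than $1/4$, and let $I(s)$ be the smallest such arc. Set $W'=(M \cap S_2) \setminus W$. Given $g \in G$, say that $s \in W$ is \emph{$g$-regular} if $gs \in W$ and $I(gs)=gI(s)$. Our goal is the following statement.

\begin{prop}\label{prop:traces}
After replacing $M$ with its symmetric difference with a $G$-invariant subset, which does not change $\ell$, the following assertions hold.
\begin{itemize}
\item[(i)] Let $A \leq G$ be a finitely generated subgroup acting trivially on an open arc $I \subset N$. All but finitely many of the $s \in M \cap S_2$ whose trace meets $I$ have a finite $A$-orbit.
\item[(ii)] The family $(I(s))_{s \in W}$ is null. For every $g \in G$, all but finitely many elements of $W$ are $g$-regular.
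\item[(iii)] The function $h \mapsto |hW' \triangle W'|$ is bounded on every fragmented subgroup of $G$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $s \in S_2$. Call a finitely generated subgroup $A$ a \emph{test group} for $s$ if $As$ is infinite and $A$ acts trivially on an open arc $I \subset N$ meeting $C(s)$. Then $D_I$ commutes with $A$ and moves $s$, so $As$ is not essential by Lemma \ref{lem:centraliser}. Thus, up to finitely many points, $As$ lies either in $M$ or in $S \setminus M$. We call $A$ \emph{positive} or \emph{negative} accordingly.

\begin{claim}
Test groups for $s$ exist, and they all have the same sign.
\end{claim}

Let $x \in C(s)$, and let $J \ni x$ be an open arc whose closure misses another point of $C(s)$. Some $a \in D_J$ moves $s$. The subgroup $B \leq D_J$ given by Lemma \ref{lem:DI}(iii) then has an infinite orbit through $s$, so it is a test group.

Next, let $A$ and $B$ be commuting test groups with $A$ negative. For $b \in B$, the orbit $Abs=bAs$ is infinite and has finitely many points in $M$. Only finitely many $A$-orbits meet both $M$ and its complement, so $Bs \cap M$ is finite, and $B$ is negative.

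Finally, every test group commutes with the test groups supported close enough to a suitable point of $C(s)$, and test groups supported close to distinct points commute. As $C(s)$ has at least two points, the claim follows.

\medskip
The resulting sign of $s$ is constant on $G$-orbits, because $M$ is commensurated. Replace $M$ with its symmetric difference with the set of positive elements of $S_2$. Now all test groups are negative. In the situation of (i), an element $s$ with infinite $A$-orbit lies in one of the finitely many $A$-orbits meeting both $M$ and its complement, and this orbit has finitely many points in $M$. This proves (i).

\begin{claim}\label{claim:fix}
For all $\varepsilon>0$ and $a \in D$, the element $a$ fixes all but finitely many of the $s \in M \cap S_2$ whose trace has diameter at least $\varepsilon$.
\end{claim}

By Lemma \ref{lem:DI}(ii), we may assume that $a \in D_J$ with $|J|<\varepsilon$. Let $B \leq D_J$ be given by Lemma \ref{lem:DI}(iii). The traces under consideration meet $N \setminus \overline{J}$, which is a union of at most two open arcs. By (i), all but finitely many of these $s$ have a finite $B$-orbit, and so are fixed by $a$. The claim is proved.

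\medskip
Consider a sequence of distinct elements of $M \cap S_2$ whose traces converge, in the Hausdorff sense, to a closed subset $L \subset S^1$. If $L$ has two points, then it meets $N$ and it is $D$-invariant by Claim \ref{claim:fix}, so $L=S^1$. By compactness, we deduce that $(I(s))_{s \in W}$ is null, and that every open arc meets the traces of all but finitely many elements of $W'$. As $M$ is commensurated and every $g \in G$ is uniformly continuous, (ii) follows. In particular, $W$ and $W'$ are commensurated.

Let $H=\langle h_1,\ldots,h_r \rangle$, where $h_i$ is the identity on an open arc $I_i$. Fix a short open arc $I$ with closure in $N$, and $a_i \in D$ such that $a_iI \subset I_i$. The group $A$ generated by the $a_i^{-1}h_ia_i$ acts trivially on $I$. By (i), all but finitely many elements of $W'$ have a finite $A$-orbit. All but finitely many of these finite orbits lie in $W'$, since $W'$ is commensurated, and are pointwise fixed by the $a_i$, by Claim \ref{claim:fix}. So $W'$ is the union of a finite set and of an $H$-invariant set. This proves (iii).
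\end{proof}

From now on, $M$ is normalised as in the proposition. For an open arc $J \subset N$, set
$$\ell_J(g)=\#\{s \in gM \triangle M \mid C(s) \cap J \neq \emptyset\}.$$
Every element counted here belongs to $S_1$, to $gW \triangle W$, or to $gW' \triangle W'$. Properness will only be used through the next observation.

\begin{lemma}\label{lem:proper}
Assume that $\ell$ has finite sublevel sets. If $|g_k^{-1}J| \to 0$, then $\ell_J(g_k)$ is unbounded.
\end{lemma}

\begin{proof}
Fix a non-trivial $a \in D_J$. It fixes every $s$ whose trace misses $J$, so
$$\ell(g_k^{-1}ag_k)=|ag_kM \triangle g_kM| \leq \ell(a)+2\ell_J(g_k).$$
The element $g_k^{-1}ag_k$ is non-trivial and supported in $g_k^{-1}J$, so it takes infinitely many values as $k$ varies.
\end{proof}

\section{The depth function}\label{section:depth}

In this section and the next, $G$ is a finitely generated locally moving group, $H \leq G$ is a fragmented subgroup acting minimally on $N$, and $\ell$ has finite sublevel sets.

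\begin{definition}
The \emph{depth} of $x \in S^1$ is $d(x)=\#\{s \in W \mid x \in I(s)^\circ\}$. We set $Z_n=\{x \mid d(x) \leq n\}$ and $Z=\bigcup_n Z_n$.
\end{definition}

The set $Z$ is $G$-invariant by Proposition \ref{prop:traces}(ii). We will prove:

\begin{thm}\label{thm:depth}
The set $Z$ is dense, and each $Z_n$ is finite.
\end{thm}

\subsection{Tame elements}

Given $g \in G$, a \emph{$g$-ray} is a sequence $(g^ks)_{k \geq 0}$ of $g$-regular elements of $W$ whose first term is not $g^{-1}$-regular. There are finitely many $g$-rays. The terms of a ray are distinct, so the lengths of their arcs tend to zero. We say that $g$ is \emph{tame} if the sink of each of its bumps is covered by all the arcs of some $g$-ray. A ray can serve at most two bumps, so a tame element has finitely many bumps.

\begin{lemma}\label{lem:tame}
Every element $g$ of a fragmented subgroup of $G$ is tame.
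\end{lemma}

\begin{proof}
Consider a bump of $g$, say with sink $p^+$. Let $J$ be an open arc with closure in the bump and with pairwise disjoint $\langle g \rangle$-translates. As $|g^nJ| \to 0$, the sequence $\ell_J(g^{-n})$ is unbounded by Lemma \ref{lem:proper}.

The sets $g^{-n}M \triangle M$ lie in a fixed finite union of $\langle g \rangle$-orbits, and an orbit in $S_1$ contains at most one element whose trace meets $J$. So the contribution of $S_1$ to $\ell_J(g^{-n})$ is bounded. The contribution of $W'$ is bounded by Proposition \ref{prop:traces}(iii). Hence there is an orbit $O=\{s_k=g^ks_0 \mid k \in \mathbb{Z}\}$ such that the number of elements of $O \cap (g^{-n}W \triangle W)$ whose trace meets $J$ is unbounded.

The set $\{k \mid s_k \in W\}$ is commensurated by the shift, and it is neither finite nor cofinite. So it agrees with $\{k \geq 0\}$ or with $\{k<0\}$ up to a finite set. In both cases, $O \cap (g^{-n}W \triangle W)$ differs from $\{s_{-n},\ldots,s_{-1}\}$ by a bounded number of elements. Therefore $C(s_{-k})$ meets $J$, or equivalently $C(s_0)$ meets $g^kJ$, for infinitely many $k>0$. In particular, every $C(s_k)$ accumulates at $p$ from the right.

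So infinitely many $s_{-k}$ have traces of diameter at least the distance from $p$ to $J$, and only finitely many of them can lie in $W$. We conclude that $s_k \in W$ and $s_{-k} \notin W$ for large $k$. Thus $O$ contains a $g$-ray, whose arcs cover $p^+$.
\end{proof}

\begin{lemma}\label{lem:break}
Assume that $g \in G$ is the identity on one side of a point $p$, and has a bump ending at $p$ on the other side. Then $p \in Z$, and infinitely many arcs $I(s)$ have $p$ as an endpoint and lie in the closure of the bump. Such points $p$ are dense.
\end{lemma}

\begin{proof}
Say that $g$ is the identity on an open arc $I \subset N$ immediately to the left of $p$. If $I(s)$ is short and contains $p$ in its interior, then $C(s)$ meets $I$, and the right endpoint of $I(s)$ lies in the bump. So no non-zero power of $g$ preserves $C(s)$. By Proposition \ref{prop:traces}(i) applied to $\langle g \rangle$, there are finitely many such $s$. Hence $p \in Z$.

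Up to inverting $g$, the sink of the bump is $p^+$. By Lemma \ref{lem:tame}, it is covered by infinitely many arcs $I(s)$, and only finitely many of them contain $p$ in their interior. Finally, a non-trivial element of any $D_J$ has finitely many bumps, and the left endpoint of the leftmost one is a point of $J$ as in the statement.
\end{proof}

This proves the first assertion of Theorem \ref{thm:depth}.

\subsection{Rigid arcs and expansions}\label{section:expansions}

There is some $\eta>0$ such that every arc has an $H$-translate of length at least $\eta$. Indeed, fix a non-trivial $h \in H$ which is the identity on an open arc. It has a bump $B$ with an endpoint $p \in N$. By minimality, every arc has a translate containing $p$ in its interior, and a power of $h$ then makes it longer than $|B|/2$.

Let $\Gamma$ be a finitely generated group such that $H \leq \Gamma \leq G$ and all of whose elements are tame. We will first take $\Gamma=H$, and later $\Gamma=G$. Fix a finite symmetric generating set $\Sigma$ of $\Gamma$. Let $P$ be the finite set consisting of the endpoints of the arcs $I(s)$ such that $s$ fails to be $\sigma$-regular for some $\sigma \in \Sigma$, together with their images under $\Sigma$. For $\sigma \in \Sigma$ and $x \in Z$, the regular elements cancel in the difference $d(\sigma x)-d(x)$. Hence
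\begin{equation}\label{eq:cocycle}
d \circ \sigma-d \ \text{ is locally constant on } Z \setminus P.
\end{equation}
Set $P_0=P \cap Z$. Fix $0<\delta_0 \leq \eta$ such that, whenever $|I(s)|<\delta_0$, the element $s$ is $\sigma$-regular for all $\sigma \in \Sigma$ and $I(s)^\circ \cap P_0=\emptyset$.

For a word $w=\sigma_m \cdots \sigma_1$ over $\Sigma$, write $w_t=\sigma_t \cdots \sigma_1$. The word is \emph{thin} on an arc $U$ if $|w_tU|<\delta_0$ for all $0 \leq t \leq m$. In this case, the inverse word is thin on $wU$, and every $s \in W$ with $I(s) \subset U$ is $w$-regular.

An arc $U$ of length less than $\delta_0$ is \emph{rigid} if every word which is thin on $U$ and preserves $U$ is the identity on $U$. The image of a rigid arc under a thin word is rigid. Moreover, two thin words sending a rigid arc to the same image agree on it.

\begin{lemma}\label{lem:rigid}
Let $w$ be thin on $U$, with $wU=U$ and $w|_U \neq \mathrm{id}$. Then $w$ has no fixed point in $U^\circ$, and neither endpoint of $U$ lies in $Z$. In particular, an arc of length less than $\delta_0$ with an endpoint in $Z$ is rigid.
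\end{lemma}

\begin{proof}
Otherwise, some bump of $w$ contained in $U$ has an endpoint $p$ in $U^\circ \cup Z$. Up to inverting $w$, its sink is a side of $p$, so this side is covered by the arcs of a $w$-ray. These arcs shrink to $p$, and if $p \in Z$ only finitely many contain $p$ in their interior. So they are eventually contained in $U$. But every $s$ with $I(s) \subset U$ is $w^{-1}$-regular and satisfies $I(w^{-1}s) \subset U$. Going backwards along the ray, we find that its first term is $w^{-1}$-regular, a contradiction.
\end{proof}

\begin{definition}
A set $\mathcal{F}$ of rigid arcs is \emph{admissible} if it is commensurated by $\Gamma$ and if every point of $Z$ is interior to only finitely many of its arcs.
\end{definition}

An admissible set is null, because $Z$ is dense. A finite union of admissible sets is admissible. A first example is the set $\mathcal{R}$ of those arcs $I(s)$, $s \in W$, which are rigid.

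Let $\mathcal{F}$ be admissible. Fix $0<\delta_1 \leq \delta_0$ such that every $I \in \mathcal{F}$ with $|I|<\delta_1$ satisfies $I^\circ \cap P_0=\emptyset$ and $\sigma I \in \mathcal{F}$ for all $\sigma \in \Sigma$. An \emph{expansion} of an arc $U$ with $|U|<\delta_1$ is a shortest word $w$ such that $|wU| \geq \delta_1$. We then write $U_t=w_tU$. An arc $I \in \mathcal{F}$ containing $U_t$ is \emph{inherited} at time $t$ if the arcs $w_jw_t^{-1}I$, for $0 \leq j \leq t$, all have length less than $\delta_1$. In that case they all belong to $\mathcal{F}$. In particular, $w_t^{-1}I$ is an arc of $\mathcal{F}$ containing $U$.

\begin{lemma}\label{lem:inherited}
There is a constant $c=c(\mathcal{F})$ with the following property. For every expansion $w=\sigma_m \cdots \sigma_1$ of an arc $U$ and every $t<m$, all but at most $c$ of the arcs of $\mathcal{F}$ containing $U_t$ are inherited.
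\end{lemma}

\begin{proof}
Let $\mathcal{E}$ be the finite set of the arcs of $\mathcal{F}$ of length at least $\delta_1$. By rigidity, thin words induce only finitely many maps between arcs of $\mathcal{E}$. Let $L$ be such that each of these maps is induced by a word of length at most $L$.

Let $I \in \mathcal{F} \setminus \mathcal{E}$ contain $U_t$, and assume that it is not inherited. Set $I_j=w_jw_t^{-1}I$. Let $i<t$ be maximal and $j>t$ minimal such that $|I_i|,|I_j| \geq \delta_1$; the index $j$ exists because $I_m \supset U_m$. The arcs $I_i,\ldots,I_j$ belong to $\mathcal{F}$. So $\sigma_j \cdots \sigma_{i+1}$ is thin on $I_i \in \mathcal{E}$ and sends it to $I_j \in \mathcal{E}$. It can be replaced with a word of length at most $L$ without changing $wU$, hence $j-i \leq L$. As $I$ is determined by $i$ and $I_i$, we can take $c=(L+1)\,\#\mathcal{E}$.
\end{proof}

\subsection{Finiteness of the sublevel sets}

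\begin{proof}[Proof of Theorem \ref{thm:depth}]
We take $\Gamma=H$, which is allowed by Lemma \ref{lem:tame}, and $\mathcal{F}=\mathcal{R}$. Assume that $Z_n$ is infinite. Then there are arcs $U^k$ with endpoints in $Z_n$ such that $|U^k| \to 0$. We will expand them so as to contradict Lemma \ref{lem:proper}.

Let $\rho(x)$ be the number of arcs of $\mathcal{R}$ containing $x$ in their interior. Let $\Pi$ be the finite set of the points which are traces of elements of $S_1 \cap (\sigma^{-1}M \triangle M)$ for some $\sigma \in \Sigma$. Let $r$ be an upper bound for the finite values of $\rho$ on $\Pi$. Choose $0<\delta \leq \delta_1$ such that every arc $K$ of length less than $\delta$ satisfies:
\begin{itemize}
\item $|\sigma K|<\delta_0$ for all $\sigma \in \Sigma$;
\item if $K$ contains a point $p \in \Pi$ with $\rho(p)=\infty$, then it lies in more than $2n+1+c$ arcs of $\mathcal{R}$.
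\end{itemize}
We may assume that $|U^k|<\delta$. Follow an expansion of $U^k$ until the image first has length at least $\delta$, and let $g_k$ be the word read so far. It is thin on $U^k$.

An arc strictly containing $U^k$ has an endpoint of $U^k$ in its interior, so at most $2n+1$ arcs of $\mathcal{R}$ contain $U^k$. By Lemma \ref{lem:inherited}, each image $U^k_t$ preceding $g_kU^k$ lies in at most $2n+1+c$ arcs of $\mathcal{R}$. Hence, for these images,
\begin{equation}\label{eq:singular}
\rho(p) \leq r \quad \text{for every } p \in \Pi \cap U^k_t.
\end{equation}

Up to extracting a subsequence, the arcs $g_kU^k$ contain a common arc $V$. Fix an arc $V' \subset V^\circ \cap N$. Let $c'$ be the number of $s \in W$ such that $I(s)$ meets $V'$ without being contained in $V$; it is finite by nullity. By Lemmas \ref{lem:break} and \ref{lem:rigid}, a side of some interior point of $V'$ is covered by infinitely many arcs of $\mathcal{R}$. So there is an open arc $J \subset V'$ on which $\rho>r+c'$.

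Let us bound $\ell_J(g_k)$. The contribution of $W'$ is bounded because $g_k \in H$. Three kinds of elements $s$ whose trace meets $J$ remain.

\medskip \noindent
\textbf{Case 1:} $s \in W \setminus g_kW$. The arc $I(s)$ is not contained in $g_kU^k$, since otherwise $s$ would be $g_k^{-1}$-regular. So there are at most $c'$ such elements.

\medskip \noindent
\textbf{Case 2:} $s \in g_kW \setminus W$. The arc $I(g_k^{-1}s)$ meets the interior of $U^k$, and for the same reason it is not contained in $U^k$. So it has an endpoint of $U^k$ in its interior. There are at most $2n$ such elements.

\medskip \noindent
\textbf{Case 3:} $s \in S_1 \cap (g_kM \triangle M)$. Write $C(s)=\{y\}$. Exactly one of $g_k^{-1}s$ and $s$ lies in $M$. So, as we apply the letters of $g_k$ to $g_k^{-1}s$, some letter changes membership in $M$. Just before this letter, the trace is a point $p \in \Pi \cap U^k_t$. The rest of the word is thin on $U^k_t$ and sends $p$ to $y$. Therefore, the arcs of $\mathcal{R}$ which lie in $g_kU^k$ and have $y$ in their interior pull back to arcs of $\mathcal{R}$ having $p$ in their interior. By \eqref{eq:singular}, we get $\rho(y) \leq r+c'$, contradicting $y \in J$. So this case does not occur.

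\medskip
Thus $\ell_J(g_k)$ is bounded although $g_k^{-1}J \subset U^k$. This contradicts Lemma \ref{lem:proper}.
\end{proof}

\begin{cor}\label{cor:tame}
Every element $g \in G$ is tame.
\end{cor}

\begin{proof}
Fix a bump of $g$ and a point $y \in Z$ in it. By Theorem \ref{thm:depth}, $d(g^ny) \to \infty$. Draw an arrow from $s$ to $gs$ whenever $s \in W$ is $g$-regular. The components of the resulting graph on $W$ are cycles and lines, together with finitely many finite segments, backward half-lines and $g$-rays. Let us count the $s$ such that $g^ny \in I(s)^\circ$. If $s$ has $n$ successive predecessors in the graph, then $y \in I(g^{-n}s)^\circ$, so there are at most $d(y)$ such elements. Finite segments contribute a bounded amount. Every other $s$ is among the first $n$ terms of a ray $(g^ks_0)_{k \geq 0}$, and these terms contribute $\#\{1 \leq j \leq n \mid g^jy \in I(s_0)^\circ\}$. So, for some ray, $I(s_0)$ contains $g^jy$ for infinitely many $j>0$. This arc covers the sink of the bump, and so do its images.
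\end{proof}

\section{Constructing the conjugacy}\label{section:conjugacy}

We cannot yet apply Lemma \ref{lem:criterion} to the depth, because $d \circ g-d$ may jump at points outside $Z$. So we construct a better family of arcs. By Corollary \ref{cor:tame}, we may use Section \ref{section:expansions} with $\Gamma=G$, and all its notation now refers to this choice. A set of arcs is \emph{full} if every side $x^\pm$ is covered by infinitely many of its arcs.

\begin{prop}\label{prop:full}
There is a full admissible set all of whose arcs have their endpoints in $Z$.
\end{prop}

A word $w$ is \emph{smooth} on an arc $V$ if it is thin on $V$ and no $w_tV$ has a point of $P_0$ in its interior. The inverse word is then smooth on $wV$, and $d \circ w-d$ is locally constant on $Z \cap V^\circ$ by \eqref{eq:cocycle}. A \emph{tile} is an arc $V$ with endpoints in $Z$ such that $|V|<\delta_0$ and $V^\circ \cap P_0=\emptyset$. We denote by $\mathcal{J}(V)$ the set of the images of $V$ under smooth words.

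\begin{lemma}\label{lem:tile}
For every tile $V$, the set $\mathcal{J}(V)$ is admissible.
\end{lemma}

\begin{proof}
We begin with a unique continuation property.

\begin{claim}\label{claim:identity}
If two words $g,h$ are smooth on $V$ and agree at a point $z \in Z \cap V^\circ$, then they agree on $V$.
\end{claim}

Set $u=gz=hz$. Near $z$, both $d \circ g-d$ and $d \circ h-d$ are equal to $d(u)-d(z)$ on $Z$. So $gh^{-1}$ preserves the depth of the points of $Z$ near $u$. It has no bump ending at $u$, since otherwise infinitely many points would have the same finite depth. As it has finitely many bumps, it is the identity near $u$. Thus $g=h$ near $z$.

Consider the largest subarc of $V$ around $z$ on which $g=h$. If it has an endpoint $y \in V^\circ$, then $h^{-1}g$ is the identity on one side of $y$ and has a bump ending at $y$ on the other side. So $y \in Z$ by Lemma \ref{lem:break}, and the previous paragraph shows that $g=h$ near $y$. This contradiction proves the claim.

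\medskip
Now fix $u \in Z$, and let $v,v'$ be the endpoints of $V$. Suppose that $g$ is smooth on $V$ and that $z:=g^{-1}u$ lies in $V^\circ$. An arc $I(s)$ having $z$ in its interior either has $v$ or $v'$ in its interior, or lies in $V$, in which case $s$ is $g$-regular. Hence $d(z) \leq d(u)+d(v)+d(v')$. By Theorem \ref{thm:depth}, there are finitely many possibilities for $z$, and each determines $gV$ by Claim \ref{claim:identity}. So $u$ is interior to finitely many arcs of $\mathcal{J}(V)$.

In particular, $\mathcal{J}(V)$ is null. For $\sigma \in \Sigma$, all but finitely many $I \in \mathcal{J}(V)$ therefore satisfy $|\sigma I|<\delta_0$ and $I^\circ \cap \sigma^{-1}P_0=\emptyset$, and so $\sigma I \in \mathcal{J}(V)$. Finally, the arcs of $\mathcal{J}(V)$ are rigid by Lemma \ref{lem:rigid}.
\end{proof}

We first deal with the points outside $Z$, and then with the points of $Z$.

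\begin{lemma}\label{lem:F1}
There is an admissible set $\mathcal{F}_1$ such that every $x \notin Z$ is interior to infinitely many of its arcs.
\end{lemma}

\begin{proof}
Let $\mathcal{M}$ be the set of the arcs $I(s)$ of length less than $\delta_0$. A word which is thin on an arc of $\mathcal{M}$ keeps it in $\mathcal{M}$, and so is smooth on it. Let $\mathcal{E}$ be the finite set of the $I \in \mathcal{M}$ such that $|\sigma I| \geq \delta_0$ for some $\sigma \in \Sigma$. Since $\delta_0 \leq \eta$, every arc of $\mathcal{M}$ is sent to an arc of $\mathcal{E}$ by a thin word.

If $I \in \mathcal{E}$ is not rigid, Lemma \ref{lem:rigid} gives a thin word $q$ preserving $I$ and without fixed point in $I^\circ$. Choose a tile $V_I \subset I^\circ$ such that the interiors of the $q^kV_I$, $k \in \mathbb{Z}$, cover $I^\circ$. Let $\mathcal{F}_1$ be the union of $\mathcal{R}$ and of these finitely many sets $\mathcal{J}(V_I)$.

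By construction, if $x$ is interior to an arc $K \in \mathcal{M}$, then it is interior to an arc of $\mathcal{F}_1$ contained in $K$. If $x \notin Z$, the arc $K$ can be chosen arbitrarily short.
\end{proof}

\begin{lemma}\label{lem:F2}
The set $\mathcal{F}_1$ is contained in a full admissible set $\mathcal{F}_2$.
\end{lemma}

\begin{proof}
Let $\delta_1$ and $c$ be the constants associated to $\mathcal{F}_1$. For every $p \in P \setminus Z$, choose $c+1$ arcs of $\mathcal{F}_1$ having $p$ in their interior, and let $\mathcal{A}$ be the finite set of all the chosen arcs. Fix $n$ such that $P_0 \subset Z_n$. Choose $0<\delta \leq \delta_1$ such that:
\begin{itemize}
\item an arc of length less than $\delta$ which meets $P \setminus Z$ lies in $c+1$ arcs of $\mathcal{A}$;
\item distinct points of $Z_n$ are at distance at least $\delta$.
\end{itemize}
Let $n'$ be the number of $s \in W$ with $|I(s)| \geq \delta$. For every $u \in Z_{n'}$, choose two tiles of length less than $\delta$ having $u$ as an endpoint, one on each side. Let $\mathcal{F}_2$ be the union of $\mathcal{F}_1$ and of the finitely many corresponding sets $\mathcal{J}(V)$.

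Consider a side, say $x^+$, which is covered by only finitely many arcs of $\mathcal{F}_1$. Then $x \in Z$. Let $\Phi$ be the set of the maps, induced by thin words, from an arc of $\mathcal{F}_1$ covering $x^+$ onto an arc of $\mathcal{A}$. By rigidity, $\Phi$ is finite, and its elements send $x$ into $Z$. So every sufficiently short arc $U=[x,y]$ has the following properties: $|U|<\delta$; the image $\phi(U)$ misses $P \setminus Z$ for every $\phi \in \Phi$; and $U \subset I(s)$ whenever $x \in I(s)^\circ$.

Let $w$ be an expansion of such an arc $U$, let $e$ be the first time at which $|U_e| \geq \delta$, and set $x_t=w_tx$. For $t<e$, the arc $U_t$ misses $P \setminus Z$. Indeed, it would otherwise lie in $c+1$ arcs of $\mathcal{A}$. One of them would be inherited by Lemma \ref{lem:inherited}, so that $U_t=\phi(U)$ for some $\phi \in \Phi$.

\begin{claim}
For every $t \leq e$, if $x_t \in I(s)^\circ$ then $U_t \subset I(s)$. Moreover, $U_t^\circ \cap P=\emptyset$ for $t<e$.
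\end{claim}

The first assertion holds for $t=0$. Assume that it holds for some $t<e$. If a point $p \in P_0$ lies in $U_t^\circ$, then $d(x_t) \leq d(p) \leq n$, contradicting $|U_t|<\delta$. So $U_t^\circ \cap P=\emptyset$. Now set $\sigma=\sigma_{t+1}$ and suppose that $x_{t+1} \in I(s)^\circ$. The arc $\sigma^{-1}I(s)$ has $x_t$ in its interior. If $s$ is $\sigma^{-1}$-regular, this arc contains $U_t$ by induction. If not, its endpoints lie in $P$, so again it contains $U_t$. The claim follows.

\medskip
As $|U_e| \geq \delta$, the claim gives $x_e \in Z_{n'}$. The tile $V$ chosen on the right of $x_e$ lies in $U_e$, and the inverse of $w_e$ is smooth on it. So $w_e^{-1}V$ is an arc of $\mathcal{F}_2$ which covers $x^+$ and lies in $U$. Since $U$ is arbitrarily short, $\mathcal{F}_2$ is full.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:full}]
Let $\delta_1$ and $c$ be the constants associated to $\mathcal{F}_2$. Call a tile \emph{deep} if it lies in more than $c$ arcs of $\mathcal{F}_2$. By Lemma \ref{lem:F1}, every point outside $Z$ is interior to a deep tile. By Lemma \ref{lem:F2}, every point of $Z$ is a common endpoint of two deep tiles, one on each side. By compactness, there is a finite set $\mathcal{V}$ of deep tiles such that every side $x^\pm$ is covered by one of them. The set $\mathcal{J}=\bigcup_{V \in \mathcal{V}} \mathcal{J}(V)$ is admissible, and its arcs have their endpoints in $Z$. Let us show that it is full.

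Fix a side, say $x^+$, and an integer $k$. Choose $U=[x,y]$ so short that its image under any word of length at most $k$ has length less than $\delta_1$ and lies in a tile of $\mathcal{V}$. An expansion $w$ of $U$ then has length greater than $k$. For $0 \leq t \leq k$, choose $V_t \in \mathcal{V}$ containing $U_t$. By Lemma \ref{lem:inherited}, some arc of $\mathcal{F}_2$ containing $V_t$ is inherited. So the inverse of $w_t$ is smooth on $V_t$, and $K_t:=w_t^{-1}V_t$ is an arc of $\mathcal{J}$ containing $U$.

If $(V_t,K_t)=(V_{t'},K_{t'})$, then $w_t$ and $w_{t'}$ agree on $K_t$ by rigidity. So $U_t=U_{t'}$, and $t=t'$ by minimality of $w$. Therefore, at least $(k+1)/\#\mathcal{V}$ arcs of $\mathcal{J}$ cover $x^+$. As $k$ is arbitrary, $\mathcal{J}$ is full.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Subgroups of $T$ act properly on a CAT(0) cube complex by \cite{Far05}. Conversely, assume that $G$ acts properly, and let $\mathcal{J}$ be given by Proposition \ref{prop:full}. For $x \in Z$, let $h(x)$ be the number of arcs of $\mathcal{J}$ having $x$ in their interior. Set $Y=Z$ if $N=S^1$. If $N=(0,1)$, set $Y=Z \cup \{0\}$, with $h(0)=0$ if $0 \notin Z$.

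The set $Y$ is dense and $G$-invariant. As $\mathcal{J}$ is full, the sublevel sets of $h$ have no accumulation point, so they are finite. For $g \in G$, the function $h \circ g-h$ can only jump at the endpoints of the finitely many arcs of $g^{-1}\mathcal{J} \triangle \mathcal{J}$, and at $0$ if $N=(0,1)$. All these points belong to $Y$. By Lemma \ref{lem:criterion}, $G$ is conjugate into $T$. If $N=(0,1)$, we take $o=0$, and the conjugate lies in $F$.
\end{proof}

\section{Applications}\label{section:applications}

\subsection{Simple groups and overgroups of $F$}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
Assume that $G$ is simple and locally moving. The elements which are the identity on some open arc generate a non-trivial normal subgroup, hence $G$ itself, and finitely many of them suffice. So $G$ is fragmented. It acts minimally, and Theorem \ref{thm:main} applies.

Assume now that $G$ contains $F$. The group $F$ is fragmented and locally moving on $(0,1)$. If $G$ fixes $0$, the theorem applies with $N=(0,1)$. If some $g \in G$ moves $0$, then $\langle F,gFg^{-1} \rangle$ is fragmented and locally moving on $S^1$, and the theorem applies with $N=S^1$.
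\end{proof}

\subsection{Bieri--Strebel groups}

Let $A_0 \leq A$ be the submodule generated by the $(\lambda-1)a$ with $\lambda \in \Lambda$ and $a \in A$. It is dense in $\mathbb{R}$. We use the following criterion \cite[Theorem A4.1]{BS}: two compact intervals with endpoints in $A$ are related by a piecewise linear homeomorphism with slopes in $\Lambda$ and breakpoints in $A$ if and only if their lengths are congruent modulo $A_0$.

\begin{proof}[Proof of Corollary \ref{cor:BS}]
Set $G=G(A,\Lambda)$. Assume first that $\Lambda=\langle n \rangle$ for an integer $n \geq 2$ and that $A \subset \mathbb{Q}$. The breakpoints of a finite generating set lie in $\frac{1}{r}\mathbb{Z}[1/n]$ for some integer $r \geq 1$. Rescaling by $r$ embeds $G$ into the Higman--Thompson group $F_{n,r}$. This is a diagram group over the semigroup presentation $\langle x \mid x=x^n \rangle$, so it acts properly on a CAT(0) cube complex by \cite{Far03}.

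Conversely, assume that $G$ acts properly. By the criterion above, any point can be moved by an element of $G$ with arbitrarily small support, so $G$ is locally moving. Also, for $g \in G$ and $a \in A \cap (0,1)$, some $f \in G$ agrees with $g$ on $[0,a]$ and is the identity near $1$. Writing $g=f \cdot f^{-1}g$, we see that $G$ is fragmented. By Theorem \ref{thm:main}, $G$ is conjugate into $F$.

The group of germs of $G$ at $0$ is $\Lambda$, and that of $F$ is cyclic. So $\Lambda=\langle \lambda \rangle$ for some $\lambda>1$. Let $\mathcal{T}$ be the set of the preimages of the standard dyadic intervals under the conjugacy. It is null and commensurated by $G$. Given finitely many elements of $G$, they and their inverses send every short enough arc of $\mathcal{T}$ into $\mathcal{T}$. Hence:

\medskip \noindent
$(\ast)$ \emph{If $U \in \mathcal{T}$ is short enough, only finitely many arcs of length $|U|$ can be reached from $U$ by successively applying these elements and their inverses, without ever exceeding the length $|U|$.}

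\medskip
Suppose that $A \not\subset \mathbb{Q}$. Then $A_0$ contains arbitrarily small $\alpha,\beta>0$ with irrational ratio. Choose elements of $G$ which act on $[1/4,3/4]$ as the translations by $\alpha$ and $\beta$. Start from a short $U \in \mathcal{T}$ near $1/2$. At each step, translate by $\alpha$ if the left endpoint is less than $1/2$, and by $-\beta$ otherwise. We get infinitely many distinct translates of $U$, contradicting $(\ast)$.

So $A \subset \mathbb{Q}$, and we can write $\lambda=p/q$ in lowest terms. Suppose that $q \geq 2$. Fix $a \in A \cap (0,1)$ and a small positive $\varepsilon \in A_0$. Choose $f,g \in G$ such that $f(x)=a+\lambda(x-a)$ and $g(x)=x+\varepsilon$ on $[a,a+3\lambda\varepsilon]$. Take a short $U \in \mathcal{T}$ inside $(a,a+\varepsilon)$. Given $k \geq 1$, apply $f^{-k}$ and then $g$. Next, repeat $k$ times the following operation: apply $f$, and then apply $g^{-1}$ as many times as needed to bring the left endpoint into $[a,a+2\varepsilon)$. No intermediate arc is longer than $U$, and the final arc is the translate of $U$ by
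$$\varepsilon \left( \lambda^k-\sum_{i=0}^{k-1} j_i\lambda^i \right)$$
for some integers $j_i$. The rational number in brackets has denominator exactly $q^k$. So these translates are pairwise distinct, contradicting $(\ast)$ again. Hence $\lambda$ is an integer.
\end{proof}

\begin{remark}\label{remark:free}
Properness cannot be replaced with freeness in Theorem \ref{thm:main}. For $g \in F_\tau$ and $x \in [0,1)$, set $j_g(x)=\log_\tau \big(g'(x^+)/g'(x^-)\big)$, with the convention $g'(0^-)=1$. The chain rule gives $j_{gh}=j_g \circ h+j_h$. This cocycle defines an action of $F_\tau$ on the set of finitely supported functions $[0,1) \to \mathbb{Z}$, which is the vertex set of a CAT(0) cube complex. If $g \neq 1$ and $b$ is the infimum of its support, then $j_{g^n}(b)=nj_g(b)$ with $j_g(b) \neq 0$. So every non-trivial element has unbounded orbits, and the action is free.
\end{remark}

\end{document}
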